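\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{que}[lem]{Question}
\newtheorem{rmk}{Remark}[thm]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}

\begin{document}

\title[Large solutions under the weak null condition]{Global solutions with large gradient to a scalar quasilinear wave equation satisfying the weak null condition}
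\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence, without symmetry, for $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0$ in $\R^{1+3}$ for outgoing data with small energy and arbitrarily large gradient. Smallness of the scale-invariant quantity $t\pa u$, on which Lindblad's theorem rests, is replaced by an explicit one-sided inequality. Its constant is the sharp threshold for the solution to remain small. We also prove modified scattering and a formula for the timelike asymptotics of these solutions. In particular, smooth compactly supported data can produce tails whose decay exponent is arbitrarily close to any given number in $(0,1)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the future evolution, in $\R^{1+3}$, of solutions to
\begin{equation}\label{qwe}
g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0
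\end{equation}
with data
\begin{equation}\label{init}
(u,u_t)|_{t=1}=(u_0,u_1)\in C^\infty(\R^3),\qquad u_0=u_1=0\ \text{ for }|x|\ge1.
\end{equation}
Repeated indices are summed. The matrix $g(u)$ is symmetric, depends smoothly on $u$, and equals $m=\mathrm{diag}(-1,1,1,1)$ at $u=0$. We normalize $g^{00}\equiv-1$. With $r=|x|$, $\omega=x/r$ and $\widehat\omega=(-1,\omega)$, put
\begin{equation}\label{a0}
G(\omega)=\frac{dg^{\alpha\beta}}{du}(0)\,\widehat\omega_\alpha\widehat\omega_\beta,\qquad
a_0=\sup_{x\neq0}\ \tfrac12G(\omega)\,\pa_ru_0(x)\ \ge0 .
\end{equation}
The null condition holds exactly when $G\equiv0$.

Lindblad \cite{L08} proved that small data give global solutions. Their asymptotics were found by Deng--Pusateri \cite{DP}, Yu \cite{Y2,Y3} and Luk--Oh--Yu \cite{LOY}. In all these works $t\pa u$, which is invariant under the scaling of \eqref{qwe}, is small. Here we allow it to be as large as we please. Our main result (Theorem \ref{thm1}) says that outgoing data of small energy give a global, decaying solution provided that
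\[a_0<1 .\]
We then determine the behavior of this solution inside the light cone (Theorem \ref{thm2}), and show that the number $1$ cannot be increased (Theorem \ref{thm3}).

\subsection{Background}
Small solutions of quadratic wave equations in $\R^{1+3}$ may blow up \cite{J}. They are global under the null condition \cite{C86,K86}. The weak null condition of Lindblad and Rodnianski \cite{LR} asks only that H\"ormander's asymptotic equations \cite{H} have global solutions of controlled growth, and \eqref{qwe} is its basic scalar example. Small data global existence for $u_{tt}=c(u)^2\Delta u$ is due to Lindblad \cite{L92} in the radial case and to Alinhac \cite{A03} in general. The equation \eqref{qwe} is treated in \cite{L08}, and many systems in \cite{Ke}.

Beyond small data little is known about \eqref{qwe}, as is pointed out in \cite{LOY}. Speck \cite{S17} found solutions of a model equation of this form that lose hyperbolicity, and Sugiyama \cite{Su} treats large data in one space dimension. For other equations, large global solutions come from stability theorems \cite{Ya,LO} or from Christodoulou's short pulse method \cite{C09}; see \cite{MPY} for semilinear equations and \cite{DLY,DXY} for quasilinear ones. To our knowledge, in the global results for quasilinear short pulses the density of the outgoing characteristic surfaces stays close to its flat value. For the equation of \cite{DLY}, stronger pulses form shocks \cite{LY}; see also \cite{MY}. For the solutions constructed here, this density can grow like an arbitrarily large power of $t$ in some places and decay like a power of $t$ in others.

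\subsection{The geometric reduced system for large data}
Let $q$ be an outgoing optical function, that is, $g^{\alpha\beta}(u)\pa_\alpha q\pa_\beta q=0$, and regard $r$ as a function of $(t,q,\omega)$. Yu's geometric reduced system \cite{Y1,Y2} predicts that
\begin{equation}\label{red}
t\pa_ru\approx A(q,\omega),\qquad \pa_qr\approx A_1(q,\omega)\,t^{\frac12G(\omega)A(q,\omega)} .
\end{equation}
These formulas make sense for scattering data $A$ of any size. Where $GA<0$, the characteristic surfaces approach each other but never meet. Where $GA>0$, they separate, and they separate more slowly than the light cone expands exactly when $\frac12GA<1$.

\begin{que}
Does \eqref{red} govern the Cauchy problem for all time in the whole range $\frac12GA<1$, or only when $A$ is small?
\end{que}

The small data proofs lose a factor $t^{C_N\sup|A|}$ in the energy of order $N$, and they close only because this exponent is tiny. For large $A$ they give no information.

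\subsection{The main theorems}
We write $Z$ for the homogeneous vector fields $S=t\pa_t+r\pa_r$, $\Omega_{ij}=x_i\pa_j-x_j\pa_i$ and $\Omega_{0i}=t\pa_i+x_i\pa_t$, and $Z^I$ for a product of $|I|$ of them. Translations are \emph{not} included. Time derivatives at $t=1$ are computed from \eqref{qwe}.

\begin{defn}
The data \eqref{init} are \emph{$(M_0,N_0,M,\eps)$-admissible} if, at $t=1$,
\[
\|\pa u\|_{L^\infty}\le M_0,\qquad \sum_{|I|\le N_0}\|\pa Z^Iu\|_{L^\infty}\le M,\qquad \sum_{|I|\le N_0}\|\pa Z^Iu\|_{L^2}\le\eps .
\]
\end{defn}

Only $\eps$ will be small. Since the fields $Z$ are tangent to the cone $r=t$, the gradient may be large and vary rapidly near $r=1$, as long as this part of the wave is outgoing.

\begin{thm}\label{thm1}
Fix $M_0\ge1$ and $a\in[0,1)$, and let $\kappa=(1-a)/1000$. There is an integer $N_0=N_0(g,M_0,a)$ such that the following holds for every $M$ and all sufficiently small $\eps$. If the data are $(M_0,N_0,M,\eps)$-admissible and $a_0\le a$, then \eqref{qwe} has a unique smooth solution for all $t\ge1$. For a number $a_\infty\ge0$ with $|a_\infty-a_0|\les\eps^{3\kappa}$, we have
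\begin{equation}\label{decay}
|\pa u|\le\frac{2M_0}{t},\qquad \|\pa u(t)\|_{L^2}^2\les\eps^2t^{a_\infty},\qquad |u|\les(\eps^2t^{a_\infty-1})^{1/3}.
\end{equation}
Moreover, there is an optical function $q$ on a region $\W\supset\{0<t-r\le\eps^{4\kappa}t^{1-4\kappa}\}$, and there are continuous functions $A$ and $A_1>0$ on $(-\infty,0)\times\Sp$, such that $a_\infty=\sup\frac12GA$ and
\begin{equation}\label{scat}
t\pa_ru=A(q,\omega)+O\big((\eps/t)^{3\kappa}\big),\qquad
\pa_qr=A_1t^{\frac12GA}\Big(1+O\big((\eps/t)^{3\kappa}\big)\Big)\qquad\text{in }\W .
\end{equation}
Outside $\W$ we have $t|\pa u|\les(\eps/t)^{3\kappa}$.
\end{thm}

\begin{rmk}
For $u_{tt}=c(u)^2\Delta u$ with $c(0)=1$, we have $G=2c'(0)$, and the condition reads $c'(0)\pa_ru_0\le a<1$. As in Oleinik's inequality, the wave speed must increase outward more slowly than in a centered rarefaction fan. Compression of any strength is allowed.
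\end{rmk}

\begin{rmk}
After a translation and a dilation, small multiples of fixed $C_c^\infty$ data are admissible. Hence Theorem \ref{thm1} contains the global existence theorem of \cite{L08} for such data. We do not use that theorem. With strict inequalities, our hypotheses define an open set of data \eqref{init}.
\end{rmk}

The next theorem gives the timelike asymptotics. Define
\[\mathcal S(s,\omega)=\int_{-s}^0A(q,\omega)^2A_1(q,\omega)\,s^{\frac12G(\omega)A(q,\omega)}\,dq .\]

\begin{thm}\label{thm2}
Let $u$ be as in Theorem \ref{thm1} and fix $c<1$. Uniformly for $|x|\le ct$, as $t\to\infty$,
\begin{equation}\label{tail}
u(t,x)=-\frac1{4\pi}\int_{\Sp}\frac{G(\omega)}{t-x\cdot\omega}\,\mathcal S\Big(\frac{t^2-|x|^2}{2(t-x\cdot\omega)},\omega\Big)\,d\omega+O(t^{a_\infty-1-\kappa}).
\end{equation}
The integral is $O(t^{a_\infty-1})$. If $G$ does not change sign and $a_\infty>0$, then $|u(t,x)|=t^{a_\infty-1+o(1)}$ in this region.
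\end{thm}

\begin{rmk}
For small data, Yu \cite{Y3} first expressed $u$ inside the cone through its scattering data. A nonlinear formula of the type \eqref{tail} was then obtained by Luk, Oh and Yu \cite{LOY}, with a better error term; see \cite{L17} for an analogue for the Einstein equations. In \cite{Y3,LOY} the decay exponent is $1+O(\eps)$. What is new in Theorem \ref{thm2} is its validity for large scattering data, all the way to the threshold.
\end{rmk}

Finally, we show that every pulse profile below the threshold is realized, and that the threshold is sharp.

\begin{thm}\label{thm3}
Let $f=f(y,\omega)\in C_c^\infty((-\infty,0)\times\Sp)$, let $a_f=\max\frac12G\pa_yf$, and fix $\beta\in(0,1/3)$. For small $\delta>0$ there are data \eqref{init} of the form
\[u_0=\delta f\Big(\frac{r-1}\delta,\omega\Big),\qquad u_1=-\pa_yf\Big(\frac{r-1}\delta,\omega\Big)+O(\delta)\]
with the following properties.
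\begin{enumerate}[\rm a)]
\item If $a_f<1$, then Theorems \ref{thm1} and \ref{thm2} apply. We have $\sup_{t,x}|u|\les\delta^{1/3}$, and $a_\infty\to a_f$ as $\delta\to0$.
\item If $a_f>1$, then the solution exists up to a time $T_\delta$ at which $\|u(T_\delta)\|_{L^\infty}\ge\delta^\beta$.
\end{enumerate}
\end{thm}

\begin{rmk}
In part a), $\|\pa_yf\|_{L^\infty}$ is unrestricted, and for $f\not\equiv0$ the $H^s$ norm of $u_0$ tends to infinity as $\delta\to0$ for every $s>3/2$. Part b) shows that above the threshold no bound $\sup|u|\les\eps^c$ with $c>0$ can hold. This is the sense in which the threshold is sharp. We do not claim blowup there, and we do not treat $a_f=1$.
\end{rmk}

\subsection{Structure of this paper}
Section \ref{s2} contains notation and an energy inequality. In Section \ref{s3} we write \eqref{qwe} in coordinates adapted to an optical function. Sections \ref{s4} and \ref{s5} contain the a priori estimates. Theorem \ref{thm1} is deduced in Section \ref{s6}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{s7}.

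The condition $a_0<1$ is used only in the lowest order energy estimate, where it shows that $u$ decays at some polynomial rate. The main task is to show that the geometric energy of order $N$ grows at a rate $t^K$ in which $K$ may be large but \emph{does not depend on $N$}. We charge a small factor $h=(\eps/t)^\kappa$ for each vector field. For large $N$ the factor $h^N$ beats $t^K$, and interpolation returns decay at the intermediate orders.

To keep $K$ independent of $N$, we use the optical function only in a layer of relative width $h^4$ around the cone. Every top order term whose coefficient grows with $N$ is then either small or contains a good derivative in this thin layer. Terms of the second kind are absorbed by Alinhac's ghost weight \cite{A01}. New characteristic surfaces enter the layer through a timelike boundary, on which the energy gives no trace estimate. We select this boundary by averaging.

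The geometric approach comes from \cite{CK,C07,S16}, and optical functions were used for \eqref{qwe} in \cite{A03,L08,Y2}. The renormalization of the Raychaudhuri equation that prevents a loss of derivatives is that of Klainerman--Rodnianski \cite{KR} and Christodoulou \cite{C07}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
We set
\[\tau=\ln t,\qquad\rho=\frac rt-1,\qquad D=t\pa_r,\qquad v=Du,\qquad P=t^2g^{\alpha\beta}(u)\pa_\alpha\pa_\beta,\qquad\bar\pa_i=\pa_i+\omega_i\pa_t .\]
By finite speed of propagation, $u=0$ for $\rho\ge0$. At a fixed time we use the normalized norm $\|F\|^2=t^{-3}\int_{r\le t}|F|^2dx$. A subscript, as in $\|F\|_\W$, restricts the integral to a region. We fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[5/2,\infty)$.

We use the standard local theory \cite{H}. A smooth solution can be continued as long as $|u|$ stays small and $|\pa u|$ stays bounded. Indeed, since $g$ depends only on $u$, the energy and Gagliardo--Nirenberg inequalities bound the growth rate of each $\|\pa u\|_{H^k}$ by $C_k\|\pa u\|_{L^\infty}$.

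\subsection{Dependence on the parameters}
Fix $M_0\ge1$ and $\theta\in(0,1]$, and put
\[\kappa=\frac\theta{1000},\qquad h=\Big(\frac\eps t\Big)^\kappa,\qquad h_0=\eps^\kappa,\qquad N=2n-1,\qquad N_0=2N+10 .\]
The integer $n\ge1/\kappa$ is chosen in Section \ref{s5}. It is essential to distinguish two kinds of constants, both of which may change from line to line.
\begin{itemize}
\item The letter $K$ denotes constants depending only on $g$ and $M_0$.
\item The letter $C$, and the constants in $\les$, $\sim$ and $O(\cdot)$, may also depend on $\theta$, $n$ and $M$.
\end{itemize}
The parameter $\eps$ is chosen last. Note that $\int_\tau^\infty h^j\,d\tau'\les h^j$ for $j>0$.

\subsection{Elementary inequalities}
For $r<t$ we have the familiar bounds
\begin{equation}\label{flat}
|ZF|\les t|\pa F|,\qquad t^j|\pa^jF|\les|\rho|^{-j}\sum_{|I|\le j}|Z^IF| .
\end{equation}
If $F(t,\cdot)$ is Lipschitz and vanishes for $r\ge t$, then the Gagliardo--Nirenberg and Hardy inequalities give
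\begin{equation}\label{GN}
\|F\|_{L^\infty}\les\|t\pa F\|^{2/3}\|t\pa F\|_{L^\infty}^{1/3},\qquad\|F/\rho\|\les\|t\pa F\| .
\end{equation}
If $\mathcal C\subset\R^4$ is a cone with vertex $y$, fixed aperture and height $s$, then for $j<l$,
\begin{equation}\label{cone}
|\pa^jF(y)|\les s^{-j}\Big(\frac1{|\mathcal C|}\int_{\mathcal C}|F|^2\Big)^{1/2}+s^{l-j}\sup_{\mathcal C}|\pa^lF| .
\end{equation}
This follows from Taylor's formula and the equivalence of norms on polynomials of degree less than $l$.

\subsection{An energy inequality}
The density $\mathbf e[w]=\frac12(w_t^2+g^{ij}w_iw_j)$ satisfies
\begin{equation}\label{enid}
\pa_t\mathbf e[w]-\pa_i(g^{i\beta}w_\beta w_t)=-t^{-2}w_tPw-(\pa_\alpha g^{\alpha\beta})w_\beta w_t+\tfrac12(\pa_tg^{\alpha\beta})w_\alpha w_\beta .
\end{equation}
Fix a smooth nondecreasing function $\zeta$ with $\zeta'=1$ on $[0,5]$ and $\zeta'=0$ on $[6,\infty)$. Set
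\[E[w]=t^{-1}\int e^{-\zeta(|\rho|/h^4)}\,\mathbf e[w]\,dx .\]

\begin{lem}\label{ghost}
Suppose that $|u|\le h^4$ and $t|\pa u|\le2M_0$. If $w\in C^2$ vanishes for $r\ge t$, then $K^{-1}E[w]\le\|t\pa w\|^2\le KE[w]$ and
\[\frac d{d\tau}E[w]+\frac1{Kh^4}\|t\bar\pa w\|^2_{\{|\rho|\le5h^4\}}\le KE[w]+K\|Pw\|^2 .\]
\end{lem}

\begin{proof}
Multiply \eqref{enid} by $e^{-\zeta(y)}$, where $y=|\rho|/h^4$, and integrate. We have $t\pa_ty=h^{-4}-(1-4\kappa)y$ and $t\pa_iy=-\omega_ih^{-4}$. Thus the derivatives of the weight contribute
\[-h^{-4}\zeta'e^{-\zeta}\big(\mathbf e[w]+\omega_ig^{i\beta}w_\beta w_t\big)\]
and a term bounded by $K|\pa w|^2$. The last bracket differs from $\frac12|\bar\pa w|^2$ by at most $K|u||\pa w|^2$, and $|u|\le h^4$.
\end{proof}

\section{The optical function}\label{s3}

In this section we derive a system for $u$ and its characteristic surfaces, and we compute its initial values.

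\subsection{Geometric coordinates}
We describe the level sets of an optical function $q<0$, called \emph{leaves}, as graphs $\rho=\rho(\tau,\sigma,\omega)$, where $\sigma=\ln(-q)$. In the coordinates $(\tau,\sigma,\omega)$, let $X_0=\pa_\tau$ and $X_1=\pa_\sigma$. Let $\nabla_i$, $i=1,2,3$, be the Cartesian components of the gradient on $\Sp$, and let $\Delta_\omega=\nabla_i\nabla_i$. The letter $X$ stands for any of $X_0,X_1,\nabla_i$. Assuming $X_1\rho<0$, we define
\[p=\frac qt=-e^{\sigma-\tau},\qquad\phi=\rho-p,\qquad\lambda=\ln(-X_1\rho).\]
Then
\begin{equation}\label{lam}
D=-e^{-\lambda}X_1,\qquad e^\lambda=|p|-X_1\phi=|p|\,\pa_qr .
\end{equation}
The chain rule gives $t\pa_\alpha=\nu_\alpha D+T_\alpha$, where
\[T_0=X_0,\qquad T_i=(1+\rho)^{-1}\nabla_i,\qquad\nu_0=-1-(X_0+1)\rho,\qquad\nu_i=\omega_i-T_i\rho .\]
The eikonal equation is $g^{\alpha\beta}\nu_\alpha\nu_\beta=0$. For small $u$ and $\nabla\rho$ we solve it for $\nu_0$ and obtain
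\begin{equation}\label{eik}
(X_0+1)\phi=(X_0+1)\rho=H(\omega,u,\rho,\nabla\rho),\qquad H(\omega,u,\rho,\xi)=\tfrac12Gu+O(u^2+|\xi|^2).
\end{equation}
Here $H$ is smooth and depends only on the part of $\xi$ tangent to $\Sp$. For a given $u$ and a fixed $\sigma$, \eqref{eik} is a Hamilton--Jacobi equation on $\Sp$. Its characteristic field is
\[L=X_0-H_\xi\cdot\nabla .\]

We shall commute with the fields
\[\Gamma\in\{X_0+X_1,\quad\omega_i\nabla_j-\omega_j\nabla_i,\quad\omega_i(X_0-X_1)+\nabla_i\},\]
which correspond to $S,\Omega_{ij},\Omega_{0i}$ in this order. The families $\Gamma$ and $X$ are linear combinations of each other with coefficients in $C^\infty(\Sp)$, and so are their commutators. The fields $X_0,X_1$ commute with all of them.

Let $X^\flat,\Gamma_\flat$ be the same fields in the flat coordinates $(\tau,\ln(t-r),\omega)$. Since $\ln(t-r)=\sigma+\psi$ with $\psi=\ln(1+\phi/p)$, we have
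\begin{equation}\label{conv}
X=X^\flat+(X\psi)X_1^\flat,\qquad Z=\Gamma_\flat+\rho\sum c(\rho,\omega)X^\flat,
\end{equation}
where the coefficients $c$ are smooth for $\rho>-1$.

\subsection{The equations}
We collect the quantities that will be small into
\[\V=(u,\rho,\nabla\rho),\qquad\U=(\V,Xu,\nabla^2\rho),\]
where $\nabla^2\rho=(\nabla_i\nabla_j\rho)_{i,j}$. By \eqref{eik}, the derivatives of $\rho$ of order at most two with respect to $X_0$ and $\nabla$ are smooth functions of $(\omega,\U)$ that vanish at $\U=0$.

\begin{lem}\label{struct}
Put $\ell^\beta=g^{\alpha\beta}\nu_\alpha$. Then
\begin{equation}\label{P}
P=2\ell^0\big((L+b)D+Q\big).
\end{equation}
Here $b$ is a smooth function of $(\omega,\U)$ vanishing at $\U=0$. The operator $Q$ is of second order in $X_0$ and $\nabla$, has no term of order zero, and has coefficients that are smooth functions of $(\omega,\V)$. With $\Xi=Q\rho+H_uv$, we have
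\begin{equation}\label{sys}
Lv=-bv-Qu,\qquad L\lambda=-1+H_uv+H_\rho,\qquad L\Xi=f_1(\omega,\U,v),
\end{equation}
\begin{equation}\label{ell}
\Delta_\omega\rho=2\Xi+f_2(\omega,\U,v).
\end{equation}
The functions $f_1,f_2$ are smooth, and the derivative of $f_2$ with respect to $\nabla^2\rho$ vanishes at $\U=0$.
\end{lem}

\begin{proof}
We have
\[P=\ell^\beta D\,t\pa_\beta+g^{\alpha\beta}T_\alpha(\nu_\beta D+T_\beta)-g^{0\beta}t\pa_\beta .\]
Now $[D,t\pa_t]=-D$ and $[D,t\pa_i]=-(1+\rho)^{-1}(T_i-(T_i\rho)D)$. Also $\ell^\beta t\pa_\beta=\ell^\beta T_\beta$ by the eikonal equation. Therefore
\[
P=2\ell^\beta T_\beta D+\Big(g^{\alpha\beta}T_\alpha\nu_\beta-2\ell^0+\frac{\ell^iT_i\rho}{1+\rho}\Big)D+\Big(g^{\alpha\beta}T_\alpha T_\beta-g^{0\beta}T_\beta-\frac{\ell^iT_i}{1+\rho}\Big).
\]
Differentiating $g^{\alpha\beta}\nu_\alpha\nu_\beta=0$ in $\xi$ shows that $\ell^\beta T_\beta=\ell^0L$. At $\U=0$ we have $\ell=(1,\omega)$, and the coefficient of $D$ is $\nabla_i\omega_i-2=0$. This proves \eqref{P} and the first equation in \eqref{sys}. The second one is $X_1$ applied to \eqref{eik}, divided by $X_1\rho$.

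Let $f$ denote smooth functions of $(\omega,\U)$. For $Y,Y'\in\{X_0,\nabla_i\}$, differentiating \eqref{eik} twice gives $LYY'\rho=H_uYY'u+f$. The function $LY\rho$ and the $L$ derivatives of the coefficients of $Q$ are of the form $f$. Hence
\[LQ\rho=H_uQu+f=-H_u(Lv+bv)+f,\]
and so $L\Xi=f+(LH_u-H_ub)v$.

Finally, $Q=\frac12(\Delta_\omega-X_0^2+X_0)$ at $\V=0$. In $X_0^2\rho=X_0(H-\rho)$, the variable $\nabla^2\rho$ appears only with the factor $H_\xi$, which vanishes at $\V=0$. This gives \eqref{ell}.
\end{proof}

\subsection{Initial values}
From now on the data are $(M_0,N_0,M,\eps)$-admissible. By \eqref{GN} and the support condition,
\begin{equation}\label{data}
|Z^Iu|\les\min\{\eps^{2/3},|\rho|\}\qquad\text{at }t=1,\ |I|\le N_0 .
\end{equation}
For $|q|\le1/2$ and small $\tau\ge0$, let $\phi^\circ$ be the solution of \eqref{eik} that vanishes at $\tau=0$.

\begin{lem}\label{jets}
In the coordinates defined by $\phi^\circ$, at $\tau=0$ and for $|I|\le N_0-2$,
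\[|\Gamma^Iu|+|\Gamma^I\phi^\circ|\les\eps^{2/3},\qquad|\Gamma^Iv|+|\Gamma^IX\lambda|\les1 .\]
\end{lem}

\begin{proof}
Write $u=\rho\tilde u$. By \eqref{data}, $\tilde u$ has bounded $X^\flat$ derivatives at $\tau=0$. In terms of $\psi$, \eqref{eik} reads $X_0\psi=\rho^{-1}H(\omega,\rho\tilde u,\rho,\rho\nabla\psi)$. The right side is smooth in $(\omega,\rho,\tilde u,\nabla\psi)$, and $\psi=0$ at $\tau=0$. Induction on the number of factors $X_0$ shows that the derivatives of $\psi$ of order at most $N_0$ are bounded at $\tau=0$. The bounds for $u$ and $v$ follow from \eqref{conv}. The bound for $\lambda$ follows from $\lambda=\sigma-\tau+\psi+\ln(1+X_1\psi)$. The same induction applied to \eqref{eik} gives the bound for $\phi^\circ$.
\end{proof}

We set
\[\phi_*=\chi_0(\tau)\sum_{j\le N+4}\frac{\tau^j}{j!}\,(X_0^j\phi^\circ)|_{\tau=0}.\]
This function vanishes for $\tau\ge3$ and satisfies $|\Gamma^I\phi_*|\le h^{100}$ for $|I|\le N+2$. Its only purpose is to make the initial and boundary values below compatible.

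\section{The bootstrap argument and the pointwise estimates}\label{s4}

This section and the next prove the following proposition. It allows $a_0\ge1$, which we need for Theorem \ref{thm3}.

\begin{prop}\label{main}
There is $n=n(g,M_0,\theta)$ such that the following holds for every $M$ and all small $\eps$. Let the data be $(M_0,N_0,M,\eps)$-admissible, and let $T_*\in(1,\infty]$ satisfy
\begin{equation}\label{range}
\eps^2t^{a_0-1}\le(\eps/t)^\theta\qquad\text{for }1\le t<T_* .
\end{equation}
Then $u$ exists on $[1,T_*)$. On this interval there is a layer $\W$ with an optical function, as described in Section \ref{setup}, for which \eqref{B1}--\eqref{B4} and the estimates derived from them below hold.
\end{prop}

\subsection{Setup}\label{setup}
We use the pointwise norms
\[|F|_k=\sum_{|I|\le k}h^{|I|}|\Gamma^IF|,\qquad|F|'_k=\sum_{1\le|I|\le k}h^{|I|}|\Gamma^IF|,\qquad|F|^\flat_k=\sum_{|I|\le k}h^{|I|}|Z^IF| .\]
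In the \emph{flat region} $\F=\{\rho\le-h^4\}$ we put
\[\N^\flat=\sum_{|I|\le N}h^{|I|}\big(t|\pa Z^Iu|+|\rho|^{-1}|Z^Iu|\big).\]

There are two nested continuity arguments. In the outer one, we assume that $u$ exists on $[1,T]$ for some $T<T_*$, and that
\begin{equation}\label{outer}
\int_0^{\ln T}\|\N^\flat\|_\F^2\,d\tau\le1 .
\end{equation}
This assumption does not involve an optical function. For $z\in[3,4]$, define the layer and its inner boundary in the coordinates $(\tau,\sigma,\omega)$ by
\[\W=\{\tau\ge0,\ |p|\le zh^4\},\qquad\B=\{\tau\ge0,\ |p|=zh^4\}=\{\sigma=(1-4\kappa)\tau+\ln(zh_0^4)\}.\]
We solve \eqref{eik} in $\W$ with $\phi=\phi_*$ on $\{\tau=0\}\cup\B$. A leaf is called \emph{old} if it starts at $\tau=0$, and \emph{new} if it starts on $\B$ at a positive $\tau$.

In spacetime, $\B$ is the hypersurface $\rho=-zh^4+\phi_*$. It is known before \eqref{eik} is solved, it lies in $\F$, and $-\pa_z\rho\sim h^4$ on it. By \eqref{outer} and Fubini's theorem, we can therefore fix $z$ so that
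\begin{equation}\label{trace}
\int_0^{\ln T}h^4\int_{\Sp}(\N^\flat)^2\big|_\B\,d\omega\,d\tau\les1 .
\end{equation}

The method of characteristics solves \eqref{eik} for a short time, and the solution extends as long as $\V$ is small and $\nabla^2\rho$ is bounded. It is of class $C^{N+4}$ in $(t,q,\omega)$ up to $q=0$, since $\phi_*-\phi^\circ=O(\tau^{N+5})$ at the corner. The leaf $q=0$ is the cone $r=t$. The equation for $\lambda$ in \eqref{sys} shows that $\pa_qr$ remains positive. We identify $\W$ with its image in spacetime. Then $\W\subset\{|\rho|\le5h^4\}$ and $\W\cup\F=\{r<t\}$. Define
\[\N=h^{1/2}+1_\W\big(|\U|_N+|v|_N'+|\lambda|'_N\big)+1_\F\,\N^\flat,\qquad\T=1_\W\big(|\V|_N+|Xu|_N\big).\]
Thus $\T\les\N$. The quantity $\T$ collects the terms that gain from the thinness of $\W$.

In the inner continuity argument, we assume on an interval $[1,T_1]\subset[1,T]$ that
\begin{gather}
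t|\pa u|\le2M_0,\qquad\|t\pa u\|\le h^{150},\label{B1}\\
|u|_{n+2}+|\phi|_{n+2}\le h^{20}\ \text{ in }\W,\qquad|u|^\flat_{n+2}\le h^{20}\ \text{ in }\F,\label{B2}\\
|v|'_n+|\lambda|'_n\le h^{1/2}\ \text{ in }\W,\label{B3}\\
\|\N\|\le h^{-1}.\label{B4}
\end{gather}
By \eqref{data} and Lemma \ref{jets}, these hold strictly at $t=1$. We improve \eqref{B1}--\eqref{B3} in this section, and \eqref{B4} and \eqref{outer} in the next.

\subsection{First consequences}
By \eqref{B2} and \eqref{lam}, we have $|\U|_n+|X\rho|\les h^4$ in $\W$. In the overlap $\W\cap\F$, which contains $\B$,
\begin{equation}\label{over}
|p|\sim|\rho|\sim e^\lambda\sim h^4,\qquad|\psi|_{n+2}\les h^{16},\qquad|v|_n\les h^{15},\qquad|\lambda|'_n\les h .
\end{equation}
We shall often use the following remark. In a product whose factors carry at most $N+2=2n+1$ vector fields in total, at most one factor carries more than $n$.

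\begin{lem}\label{calc}
Let $1\le|I|\le N$. The following hold in $\W$.
\begin{enumerate}[\rm (a)]
\item For a smooth function $f(\omega,\U,v)$,
\[h^{|I|}\big|\Gamma^If-f_\U(\omega,0,v)\Gamma^I\U-f_v(\omega,0,v)\Gamma^Iv\big|\les h^{1/2}\N .\]
\item We have $h^{|I|}|D\Gamma^I\rho|\les\N$ and
\begin{equation}\label{Pi}
D\Gamma^Iu=\Gamma^Iv+v\,\Gamma^I\lambda+\Pi_I,\qquad h^{|I|}|\Pi_I|\les h^{1/2}\N .
\end{equation}
Here $\Pi_I$ is a sum of products $\Gamma^{I_0}v\,\Gamma^{I_1}\lambda\cdots\Gamma^{I_l}\lambda$ of total order $|I|$. In each product every $\lambda$ is differentiated, and at least two factors are differentiated.
\item For $F\in\{v,\lambda,\Xi\}$,
\[h^{|I|}|[L,\Gamma^I]F|\les h^3|F|'_{|I|}+h^{-1/2}|\V|_{|I|},\qquad h^{|I|}|[Q,\Gamma^I]u|\les\T .\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Expand by the chain rule, and attach one factor $h$ to each vector field. A differentiated $\omega$, $\U$ or $v$ is $O(h^{1/2})$ if its order is at most $n$, and it is $O(\N)$ in any case. This handles the terms with at least two such factors. The term containing only $\Gamma^I\omega$ is $O(h)$, and $h\le h^{1/2}\N$. In the two remaining terms we may replace $\U$ by $0$ in the coefficients, because $|\U|\les h^4$.

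(b) Since $X_1$ commutes with $\Gamma$, we have $D\Gamma^IF=e^{-\lambda}\Gamma^I(e^\lambda DF)$. Take $F=\rho$ and $F=u$, and argue as in (a).

(c) The first commutator is a sum of terms $c(\omega)\Gamma^JH_\xi\,\Gamma^{J'}F$ with $|J|\le|I|$, $1\le|J'|\le|I|$ and $|J|+|J'|\le|I|+1$. The extra vector field costs $h^{-1}$. We now use $|H_\xi|_k\les|\V|_k$, $|\V|_n\les h^4$ and $|F|_n'\les h^{1/2}$.

The second commutator is a sum of terms $\Gamma^Jc\,\Gamma^{J'}Xu$, up to factors depending on $\omega$. Here $c=c(\omega,\V)$, $|J|,|J'|\le|I|$ and $|J|+|J'|\le|I|+1$. A factor $h^{-1}$ is lost only if $|J|\ge1$. It is recovered from $|c|'_n\les h$ if $|J|\le n$, and from $|c|'_N\les h+|\V|_N$ and $|Xu|_n\les h^{19}$ if $|J|>n$.
\end{proof}

\begin{lem}\label{bdry}
On $\B$ we have $|\phi|_j+|X\phi|_j\les|u|_j+h^{100}$ for $j\le N+1$.
\end{lem}

\begin{proof}
Use the fields $X_0$, $X_0+(1-4\kappa)X_1$ and $\nabla_i$. All but the first are tangent to $\B$. It suffices to bound $h^{k-1}Y\phi$ for each product $Y$ of $k$ such fields, $1\le k\le j+1$. We induct on the number of factors $X_0$ in $Y$. If there are none, then $Y\phi=Y\phi_*$. Otherwise $Y\phi=Y'(H-\phi)$, where $Y'$ has one factor $X_0$ fewer. Since $H$ vanishes when $u=0$ and $\nabla\phi=0$, every term of $Y'H$ contains $u$, $\nabla\phi$, or a derivative of one of them. By \eqref{B2}, $h^{k-1}Y\phi$ is thus bounded by $C|u|_j$ and by terms covered by the induction hypothesis.
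\end{proof}

\subsection{Improving the pointwise bounds}

\begin{lem}\label{point}
The bounds \eqref{B1}--\eqref{B3} hold with their right sides multiplied by $3/4$. Moreover,
\begin{equation}\label{ode}
X_0v=O(h^3),\qquad X_0\ln\pa_qr=\tfrac12Gv+O(h^3)\qquad\text{in }\W,
\end{equation}
we have $|v|\les h_0^3$ on the new leaves, and
\begin{equation}\label{basic}
\frac d{d\tau}\int\mathbf e[u]\,dx\le\Big(\sup_{\sigma,\omega}\tfrac12Gv(\tau,\sigma,\omega)+Ch^3\Big)\int\mathbf e[u]\,dx ,
\end{equation}
where the supremum is taken over $\W$.
\end{lem}

\begin{proof}
\emph{Step 1: the function $u$.} By \eqref{B1} and \eqref{GN}, $|u|\les h^{100}$. Integrating in $\rho$ from the cone, we bound the $L^2(\Sp)$ norm of $\Gamma^Iu$ at fixed $(\tau,\sigma)$ by $C\|D\Gamma^Iu\|_\W$. We then use \eqref{Pi}, \eqref{B4} and the embedding $H^2(\Sp)\subset L^\infty$. In $\F$ we use \eqref{flat} and the embedding $H^2\subset L^\infty$ on a ball, which costs $h^{-10}$. With $l=N-2$, the result is
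\begin{equation}\label{high}
|u|_l\les h^{-11}\ \text{ in }\W,\qquad|u|^\flat_l\les h^{-11}\ \text{ in }\F .
\end{equation}

We interpolate in the following charts: $(\tau,\sigma,\omega)$ in $\W$, $(\tau,\ln(t-r),\omega)$ in $\F$ away from the axis, and $(\tau,x/t)$ near the axis. In each chart the coordinate derivatives are equivalent to the relevant vector fields. Let $\vartheta=h^{111/l}$ and $s=\vartheta h$. Each point with $\tau\ge Cs$ is the vertex of a cone of height $s$ and fixed aperture that lies in the same region, at earlier times. For $j\le n+2\le2l/3$, \eqref{cone} bounds $h^j$ times a derivative of $u$ of order $j$ by
\[C\big(\vartheta^{-j}h^{100}+\vartheta^{l-j}h^{-11}\big)\les h^{26}.\]
If $\tau<Cs$, Taylor's formula from $\tau=0$ gives instead $C(\eps^{2/3}+\vartheta^{l-j}h^{-11})$, by \eqref{data} and Lemma \ref{jets}. Thus $|u|_{n+2}\les h^{26}$ in $\W$ and $|u|^\flat_{n+2}\les h^{26}$ in $\F$.

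\emph{Step 2: the function $\phi$.} Apply $\Gamma^I$, $|I|\le n+2$, to \eqref{eik}, and move $H_\xi\cdot\nabla\Gamma^I\phi$ to the left. Each remaining term contains a factor coming from $u$ or two factors coming from $\phi$. Hence
\[(L+1+\kappa|I|)(h^{|I|}\Gamma^I\phi)=O(h^{26}).\]
At the start of each leaf $|\phi|_{n+2}\les h^{26}$, by Lemmas \ref{jets} and \ref{bdry}. Since $26\kappa<1$, integration along $L$ gives $|\phi|_{n+2}\les h^{26}$.

\emph{Step 3: the functions $v$ and $\lambda$.} By \eqref{sys} and Lemma \ref{calc}(c),
\begin{equation}\label{low}
h^{|I|}|L\Gamma^Iv|\les h^3\quad(|I|\le n),\qquad h^{|I|}|L\Gamma^I\lambda|\les h+|v|'_n\quad(1\le|I|\le n).
\end{equation}
At the start of each leaf $|v|'_n+|\lambda|'_n\les h$, by Lemma \ref{jets} and \eqref{over}. For $|I|\ge1$ the factor $h^{|I|-1}$ is nonincreasing. Integrating the equations for $h^{|I|-1}\Gamma^Iv$ and $h^{|I|-1}\Gamma^I\lambda$, we get $|v|'_n\les h$ and then $|\lambda|'_n\les(1+\tau)h$. This improves \eqref{B3}.

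Since $|H_\xi|+|H_\rho|\les h^{19}$, the equations \eqref{ode} follow from \eqref{sys} and \eqref{lam}. So $v$ changes by $O(h_0^3)$ along each line of constant $(\sigma,\omega)$. On the old leaves we obtain $|v|\le M_0+Ch_0^3$ and $\frac12Gv\le a_0+Ch_0^3$. On the new leaves we obtain $|v|\les h_0^3$ from \eqref{over}.

\emph{Step 4: the gradient and the energy.} We have $t\pa_\alpha u=\widehat\omega_\alpha v+O(h^{19})$ in $\W$ and $t|\pa u|\les h^{15}$ in $\F$. Therefore $t|\pa u|\le\frac32M_0$.

For $w=u$, the right side of \eqref{enid} is $-\frac12u_t(g^{\alpha\beta})'(u)u_\alpha u_\beta$. If we put $u=0$ and $t\pa_\alpha u=\widehat\omega_\alpha v$ in this cubic expression, it becomes $\frac12Gv\,t^{-1}\mathbf e[u]$. Hence it equals $(\frac12Gv+O(h^{19}))t^{-1}\mathbf e[u]$ in $\W$, and it is $O(h^{15})t^{-1}\mathbf e[u]$ in $\F$. The supremum in \eqref{basic} is nonnegative since $v=0$ on the cone, so \eqref{basic} follows. Together with \eqref{range}, it yields
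\[\|t\pa u\|^2\les\eps^2t^{a_0-1+Ch_0^3}\le(\eps/t)^{\theta/2}=h^{500}.\qedhere\]
\end{proof}

\section{The top order estimates}\label{s5}

We now finish the proof of Proposition \ref{main}. The point to watch is that a top order term without a gain always comes with a constant $K$, and with the same multiindex as the quantity being estimated.

\subsection{The energy}
Let $\chi=\chi_0(|p|/h^4)$ in $\W$, and extend it by zero to $\F\setminus\W$. Its $X$ derivatives are bounded and supported in $\W\cap\F$. With $\Gamma^I$ corresponding to $Z^I$, put
\[w_I=\chi\Gamma^Iu+(1-\chi)Z^Iu,\qquad F_I=\Gamma^Iu-Z^Iu .\]
Let $\eta=h_0^{1/8}$. Let $\varpi=1$ on the old leaves and $\varpi=\eta$ on the new ones. By Lemma \ref{point},
\begin{equation}\label{vw}
|v|\le K\varpi .
\end{equation}
Writing $\sum'$ for the sum over $n<|I|\le N$, we define
\[\E=\sum\nolimits'h^{2|I|}\Big(E[w_I]+\int_\W\varpi^2|\Gamma^I(\lambda,\Xi)|^2e^\lambda\,d\sigma\,d\omega\Big),\qquad B^2=\sum\nolimits'h^{2|I|}\|t\bar\pa w_I\|_\W^2 .\]
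The integral is taken at a fixed time, where $e^\lambda d\sigma=|d\rho|$. Note that $B^2\le K\E$.

\subsection{The overlap and the boundary}

\begin{lem}\label{comp}
In $\W\cap\F$, for $|I|\le N$,
\begin{equation}\label{comp1}
h^{|I|}\big(|F_I|+|XF_I|\big)\les h^4(\T+h^{10}\N).
\end{equation}
Consequently, $h^{|I|}$ times any of $t\pa F_I$, $t\pa(\chi F_I)$, $F_I/\rho$ and $[P,\chi]F_I$ is $O(\T+h^{10}\N)$.
\end{lem}

\begin{proof}
Since $X_0\phi=H-\phi$, $X_1\phi=|p|-e^\lambda$ and $\nabla\phi=\nabla\rho$, we have $|\phi|_{N+1}\les\N$. Hence $|\psi|_{N+1}\les h^{-4}\N$. Also $|u|^\flat_{N+1}\les\N$ by \eqref{flat}.

Take a product of $k\le N+1$ geometric fields applied to $u$, and replace some of them by their flat versions. By \eqref{conv}, the difference is a sum of terms
\[c(\omega)\,\Gamma_\flat^Ju\,\Gamma^{J_1}\psi\cdots\Gamma^{J_l}\psi,\qquad l\ge1,\quad|J|,|J_i|\ge1,\quad|J|+\sum_i(|J_i|-1)\le k .\]
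At most one factor has order greater than $n+2$. For the others we have $h^{|J|}|\Gamma^J_\flat u|\les h^{20}$ and $h^{|J_i|-1}|\Gamma^{J_i}\psi|\les h^{15}$. So $h^k$ times the difference is $O(h^{15}\N)$. Thus $(\Gamma^I-\Gamma^I_\flat)u$ contributes $O(h^{14}\N)$ to \eqref{comp1}.

By the second identity in \eqref{conv}, $(\Gamma_\flat^I-Z^I)u$ contributes at most
\[Ch^4h^{|I|}\sum_{|J|\le|I|+1}|\Gamma_\flat^Ju|\les h^4(\T+h^{14}\N).\]
This proves \eqref{comp1}. By \eqref{lam}, \eqref{P} and \eqref{over}, $h^4t\pa$ and $h^4P$ are operators in $X$ of orders one and two with bounded coefficients in the overlap. The last assertion follows.
\end{proof}

\begin{lem}\label{flux}
On $\B$ we have $\N\les\N^\flat+h^{1/2}$.
\end{lem}

\begin{proof}
By \eqref{comp1}, $|u|_N+|Xu|_N\les\N^\flat+h^4\N$. By Lemma \ref{bdry},
\[|\nabla^2\rho|_N\les h^{-1}|X\phi|_{N+1}\les|Xu|_N+h^{19},\qquad|\V|_N\les|u|_N+h^4 .\]
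Hence $|\U|_N\les\N^\flat+h\N$, and the same bound holds for $\T$. Lemma \ref{comp} now gives
\[h^{-4}|u|_N+\sum_{|I|\le N}h^{|I|}|D\Gamma^Iu|\les\N^\flat+h\N .\]
From $\lambda=\sigma-\tau+\ln(1+X_1\phi/p)$ and Lemma \ref{bdry} we get $|\lambda|'_N\les h+h^{-4}|u|_N$. Then \eqref{Pi} gives $|v|'_N\les\N^\flat+h^{1/2}\N$. We add these bounds and absorb the terms containing $\N$.
\end{proof}

\subsection{What the energy controls}

\begin{lem}\label{coer}
We have
\begin{gather}
\|\T\|\les B+h\|\N\|,\label{c1}\\
\sum\nolimits'h^{2|I|}\|\varpi\Gamma^I(v,\nabla^2\rho)\|_\W^2\le K\E+CB^2+Ch\|\N\|^2,\label{c2}\\
\|\N^\flat\|_\F\les\E^{1/2}+h\|\N\|,\qquad\|\N\|\les h^{1/2}+\eta^{-1}\E^{1/2}.\label{c3}
\end{gather}
\end{lem}

\begin{proof}
On a sphere of constant $(\tau,\sigma)$, let $\|\cdot\|_*$ be the norm of $L^2(e^\lambda d\omega)$. By \eqref{B3}, $|\nabla\lambda|\le Kh^{-1/2}$. Integration by parts gives
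\[\|\nabla F\|_*^2\le\|F\|_*\big(\|\Delta_\omega F\|_*+Kh^{-1/2}\|\nabla F\|_*\big).\]
We also integrate Bochner's identity
\[\textstyle\sum_{i,j}|\nabla_i\nabla_jF|^2=(\Delta_\omega F)^2+\mathrm{div}\big(\frac12\nabla|\nabla F|^2-\Delta_\omega F\,\nabla F\big)\]
against $e^\lambda$. By Young's inequality, we obtain
\begin{equation}\label{boch}
\|\nabla F\|_*\le h\|\Delta_\omega F\|_*+Kh^{-1}\|F\|_*,\qquad\|\nabla^2F\|_*\le K\|\Delta_\omega F\|_*+Kh^{-1/2}\|\nabla F\|_* .
\end{equation}
We shall take $F=\Gamma^I\rho$. Commuting one $\nabla$ at a time, we see that
\begin{equation}\label{commn}
h^{|I|}|[\nabla,\Gamma^I]\rho|\les|\rho|_N,\qquad h^{|I|}|[\nabla^2,\Gamma^I]\rho|\les|\V|_N .
\end{equation}

\emph{Proof of \eqref{c1}.} If $F$ vanishes on the cone, then $\|F\|_\W\les h^4\|DF\|_\W$. With Lemma \ref{calc}(b), this gives $\||(u,\rho)|'_N\|_\W\les h^4\|\N\|$. For $1\le|I|\le N$, \eqref{boch} and \eqref{commn} then give $h^{|I|}\|\nabla\Gamma^I\rho\|_\W\les h\|\N\|$. Since $|\V|\les h^4\le h\N$, we conclude that
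\[\||\V|_N\|_\W\les h\|\N\| .\]
It remains to estimate $X\Gamma^Iu$. If $|I|\le n$, we use \eqref{B2}. If $|I|>n$, then \eqref{comp1} allows us to replace $\Gamma^Iu$ by $w_I$. The formula $t\pa_\alpha=\nu_\alpha D+T_\alpha$ and the bound $|\rho|+|X\rho|\les h^4$ show that $|Xw_I|\les t|\bar\pa w_I|+h^4t|\pa w_I|$. Finally, $h^{|I|}t|\pa w_I|\les\N$ by \eqref{Pi} and Lemma \ref{comp}.

\emph{Proof of \eqref{c2}.} By \eqref{Pi} and Lemma \ref{comp}, and by \eqref{ell} and Lemma \ref{calc}(a),
\begin{align*}
h^{|I|}|\Gamma^Iv|&\le Kh^{|I|}\big(|Dw_I|+|\Gamma^I\lambda|\big)+C(\T+h^{1/2}\N),\\
h^{|I|}|\Gamma^I\Delta_\omega\rho|&\le Kh^{|I|}\big(|\Gamma^I\Xi|+|\Gamma^Iv|\big)+C(\T+h^{1/2}\N).
\end{align*}
The weight $\varpi\le1$ is constant on each sphere. So \eqref{c2} follows from the second inequality in \eqref{boch}, the above bound for $\nabla\Gamma^I\rho$, \eqref{commn} and \eqref{c1}.

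\emph{Proof of \eqref{c3}.} The terms of $\N^\flat$ of order at most $n$ are $O(h^{15})$. For the others we write $Z^Iu=w_I-\chi F_I$, and use Hardy's inequality, Lemma \ref{comp} and \eqref{c1}. This gives the first bound. In $\W$, the terms of $\N$ of order at most $n$ are $O(h^{1/2})$. Since $\varpi\ge\eta$, the estimates proved so far give
\[\|\N\|\les h^{1/2}+\eta^{-1}\big(\E^{1/2}+h^{1/2}\|\N\|\big).\]
The last term can be absorbed because $\eta^{-1}h^{1/2}\le h_0^{3/8}$.
\end{proof}

\subsection{The commuted equations}
Put $\mathcal R=h^{-1/2}\T+h^{1/2}\N$. By \eqref{c1},
\begin{equation}\label{Rem}
\|\mathcal R\|^2\les h^{-1}B^2+h\|\N\|^2 .
\end{equation}

\begin{lem}\label{commuted}
For $1\le|I|\le N$,
\begin{align}
h^{|I|}|L\Gamma^I(\lambda,\Xi)|&\le Kh^{|I|}|\Gamma^I(v,\nabla^2\rho)|+C\mathcal R\qquad\text{in }\W,\label{e1}\\
h^{|I|}|Pw_I|&\le Kh^{|I|}1_\W\,\varpi|\Gamma^I(v,\nabla^2\rho)|+C\mathcal R .\label{e2}
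\end{align}
\end{lem}

\begin{proof}
Apply $\Gamma^I$ to \eqref{sys} and use Lemma \ref{calc}(a) and (c). All components of $h^{|I|}\Gamma^I\U$ other than $h^{|I|}\Gamma^I\nabla^2\rho$ are bounded by $\T$. This gives \eqref{e1}. Since $b$ vanishes at $\U=0$, it also gives
\begin{equation}\label{e3}
h^{|I|}|L\Gamma^Iv+Q\Gamma^Iu|\le Kh^{|I|}|v||\Gamma^I\nabla^2\rho|+C\mathcal R .
\end{equation}
By \eqref{P} and \eqref{Pi},
\[\frac{P\Gamma^Iu}{2\ell^0}=(L\Gamma^Iv+Q\Gamma^Iu)+vL\Gamma^I\lambda+(Lv)\Gamma^I\lambda+bD\Gamma^Iu+L\Pi_I .\]
We multiply by $h^{|I|}$. The first two terms obey \eqref{e2}, by \eqref{e3}, \eqref{e1} and \eqref{vw}. The next two are $O(h^3\N)$.

In $\Pi_I$, every factor has order at most $N-1$. For $1\le|J|\le N-1$, \eqref{e1} and \eqref{e3} give
\[h^{|J|}|L\Gamma^J(v,\lambda)|\les\N+h^{-1}\T,\]
because $h^{|J|}|Q\Gamma^Ju|\les h^{-1}\T$. So in each product in $L\Pi_I$, a differentiated factor of highest order is $O(\N+h^{-1}\T)$. There is at least one more differentiated factor. Each of these has order at most $n$, and is $O(h^{1/2})$ whether or not $L$ falls on it, by \eqref{B3} and \eqref{low}. The factors $v$ and $Lv$ are bounded. Hence $h^{|I|}|L\Pi_I|\les\mathcal R$.

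In $\F$, commuting $Z^I$ with $\Box u=-(g-m)^{\alpha\beta}\pa_\alpha\pa_\beta u$ shows that $PZ^Iu$ is a combination of terms $t^2Z^J(g-m)\,\pa^2Z^{J'}u$ with $|J|+|J'|\le|I|$ and $|J'|<|I|$. By \eqref{flat},
\[h^{|I|}|PZ^Iu|\les h^{-10}|u|^\flat_{n+2}|u|^\flat_{N+1}\les h^{10}\N .\]
Since $Pw_I=\chi P\Gamma^Iu+(1-\chi)PZ^Iu+[P,\chi]F_I$, Lemma \ref{comp} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
We have $|L\lambda|+|\mathrm{div}H_\xi|\le K$, and $\varpi$ is constant on each leaf. Therefore
\[\frac d{d\tau}\int_\W\varpi^2|F|^2e^\lambda\,d\sigma\,d\omega\le K\int_\W\varpi^2(|F|^2+|LF|^2)e^\lambda\,d\sigma\,d\omega+\eta^2\int_{\Sp}|F|^2e^\lambda\big|_\B\,d\omega .\]
The last term accounts for the new leaves. Apply this to $F=\Gamma^I(\lambda,\Xi)$, and apply Lemma \ref{ghost} to $w_I$. Note that $\frac d{d\tau}h^{2|I|}=-2\kappa|I|h^{2|I|}$. Using Lemma \ref{commuted}, \eqref{c2}, \eqref{Rem} and Lemma \ref{flux}, we obtain
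\[\frac{d\E}{d\tau}+2\kappa n\,\E+\frac{B^2}{Kh^4}\le K\E+\frac{CB^2}h+Ch\|\N\|^2+C\eta^2h^4\int_{\Sp}\big((\N^\flat)^2+h\big)\big|_\B\,d\omega .\]

The constant $K$ does not depend on $n$. \emph{We now fix $n\ge1/\kappa$ with $2\kappa n\ge K+2$.} For small $\eps$, the term $CB^2/h$ is absorbed on the left. By \eqref{c3}, $Ch\|\N\|^2\le Ch^2+\E$. At $\tau=0$ we have $\E\les h_0^2$, by admissibility and Lemma \ref{jets}. We integrate and use \eqref{trace} to get
\[\sup_\tau\E+\int\E\,d\tau\les\eta^2 .\]
By \eqref{c3}, $\|\N\|\les1$, which improves \eqref{B4}. Together with Lemma \ref{point}, this closes the inner argument, so we may take $T_1=T$.

By \eqref{c3} again,
\[\int_0^{\ln T}\|\N^\flat\|_\F^2\,d\tau\les\eta^2+h_0^2 .\]
This improves \eqref{outer}. Since $|u|$ is small and $|\pa u|$ is bounded, uniformly in $T$, the solution extends to $[1,T_*)$ and \eqref{outer} holds with $T=T_*$. We can then choose one $z$ for which \eqref{trace} holds with $T=T_*$. The inner argument with this $z$ gives all the estimates on $[1,T_*)$. \qed

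\section{Proof of Theorem \ref{thm1}}\label{s6}

Take $\theta=1-a$. Then \eqref{range} holds with $T_*=\infty$, so $u$ is global and $t|\pa u|\le2M_0$. The layer $\W$ contains $\{0<t-r\le th^4\}$, and $t|\pa u|\les h^{15}$ outside it.

By the first equation in \eqref{ode}, $A(q,\omega)=\lim_{\tau\to\infty}v$ exists, and $v=A+O(h^3)$. The second equation then becomes $X_0\ln(t^{-GA/2}\pa_qr)=O(h^3)$. This defines $A_1>0$ and proves \eqref{scat}. Both limits are locally uniform, so $A$ and $A_1$ are continuous.

On the old leaves $A=\pa_ru_0+O(h_0^3)$. On the new leaves $A=O(h_0^3)$, and $A\to0$ as $q\to-\infty$ by \eqref{over}. At $t=1$ we have $\pa_ru_0=O(h_0^{15})$ outside $\W$. Hence $a_\infty=\sup\frac12GA$ is nonnegative and equals $a_0+O(h_0^3)$.

The supremum in \eqref{basic} is at most $a_\infty+Ch^3$, so $\|\pa u(t)\|^2_{L^2}\les\eps^2t^{a_\infty}$. The last bound in \eqref{decay} follows from \eqref{GN}. \qed

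\section{Timelike asymptotics and short pulses}\label{s7}

We first prove Theorem \ref{thm2}, by improving the decay of $u$ and inserting it into Kirchhoff's formula. We then construct admissible pulses and prove Theorem \ref{thm3}.

\subsection{Proof of Theorem \ref{thm2}}
In this subsection constants may also depend on $\eps$ and $c$. Put $\gamma=1-a_\infty$ and $\mu=\gamma/2+40\kappa$. For small $\eps$ we have $\gamma\ge500\kappa$, and so $\mu\le3\gamma/5-8\kappa$.

\begin{lem}\label{better}
For $|I|\le2$, we have $|\Gamma^Iu|\les t^{-\mu}$ in $\W$ and $|Z^Iu|\les t^{-\mu}$ in $\F$. Moreover,
\begin{equation}\label{Av}
|A-v|\les h^4|v|+h^{-1}t^{-\mu}\qquad\text{in }\W .
\end{equation}
\end{lem}

\begin{proof}
Write \eqref{qwe} as
\[\Box u=(g^{\alpha\beta})'(u)u_\alpha u_\beta-\pa_\alpha V^\alpha,\qquad V^\alpha=(g-m)^{\alpha\beta}u_\beta .\]
By \eqref{decay} and Poincar\'e's inequality, the first term is $O(t^{1-\gamma})$ in $L^1_x$, and $V$ is $O(t^{2-\gamma})$ in $L^1_x$. Duhamel's formula, with one integration by parts in time, bounds the spatial Fourier transform of $u$ by $Ct^{3-\gamma}$. We use this for frequencies below $t^{\gamma/5-1}$, and the energy bound above that frequency. The result is $\|u\|^2\les t^{-7\gamma/5}$. It follows that
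\[\int_{\Sp}\sup_{r\ge t/4}|u|^2\,d\omega\les\|u\|\,\|Du\|\les t^{-6\gamma/5}.\]
Thus $u$ has $L^2$ norm $O(t^{-3\gamma/5})$ on unit boxes in the charts used in the proof of Lemma \ref{point}. Apply \eqref{cone} with $s=h^2$ and $l=N-2$, and use \eqref{high}. The derivatives of order at most two are then $O(h^{-8}t^{-3\gamma/5}+h^{l-15})=O(t^{-\mu})$.

By \eqref{eik}, $(L+1)\nabla\rho=O(|u|+|\nabla u|+h^{19}|\nabla\rho|)$. Also $\nabla\rho=0$ on $\B$ for $\tau\ge3$. Since $\mu<1$, we get $|\nabla\rho|\les t^{-\mu}$, and so $|H_\xi|\les t^{-\mu}$. Now \eqref{sys} gives $|X_0v|\les h^4|v|+h^{-1}t^{-\mu}$, and Gronwall's inequality proves \eqref{Av}.
\end{proof}

Fix a point $(t_0,x_0)$ with $|x_0|\le ct_0$ and $t_0$ large. Let $\mathcal K$ be the part of its backward Minkowski light cone that lies in $\{r\le t\}$. On $\mathcal K$ we have $t\sim t_0$. By Huygens' principle and Kirchhoff's formula,
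\[u(t_0,x_0)=\frac1{4\pi}\int_{\mathcal K}(g-m)^{\alpha\beta}\pa_\alpha\pa_\beta u\,\frac{dx}{|x-x_0|}.\]
Call a quantity \emph{negligible} if it is $O(h^{-10}t^{-2\mu})$, that is, $O(t_0^{-\gamma-70\kappa})$. By \eqref{flat} and Lemma \ref{better}, the integral over $\mathcal K\setminus\W$ is negligible.

Near $r=t$, the cone $\mathcal K$ is a graph $\tau=\tau(\rho,\omega)$, and $t^{-2}|x-x_0|^{-1}dx=\mathcal J\,d\rho\,d\omega$. The functions $\tau_\rho$ and $\mathcal J$ are smooth, with bounds uniform in $(t_0,x_0)$. A direct computation gives
\[e^{\tau(0,\omega)}=s:=\frac{t_0^2-|x_0|^2}{2(t_0-x_0\cdot\omega)},\qquad\mathcal J(0,\omega)=\frac s{t_0-x_0\cdot\omega}.\]
Fix $\omega$. All integrals in $\rho$ below are taken along the corresponding curve in $\mathcal K\cap\W$. Its tangent is
\[Y=(1-\tau_\rho X_0\rho)D+\tau_\rho X_0,\qquad Y\rho=1 .\]
Since $X_0\rho=H-\rho=O(h^4)$, we have $|d\rho|=(1+O(h^4))e^\lambda d\sigma$ on the curve. We claim that
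\begin{equation}\label{L1}
\int(|v|+|Xv|)\,d\rho\les h^{-1}t^{-\mu}.
\end{equation}
Indeed, $e^\lambda v=-X_1u$, so $e^\lambda(|v|+|Xv|)\les h^{-1/2}t^{-\mu}$. This handles the range $\sigma\ge0$, whose length is at most $\tau\les h^{-1/2}$. For $\sigma\le0$ we use $|v|+|Xv|\les h^{-1/2}$ and the bound $e^\lambda\les e^\sigma t^{-\gamma}$, which follows from \eqref{ode}.

The computation in Lemma \ref{struct} shows that $t^2\pa_\alpha\pa_\beta u=\nu_\alpha\nu_\beta Dv+O(|v|+|Xv|+t^{-\mu})$. Hence
\[\mathcal J\,t^2(g-m)^{\alpha\beta}\pa_\alpha\pa_\beta u=u\,k(\omega,\V)\,Yv+O\big(t^{-\mu}(|v|+|Xv|+t^{-\mu})\big),\]
where $k$ is smooth and $k(\omega,0)=\mathcal J(0,\omega)G(\omega)$. We integrate by parts in $\rho$. The boundary term on $\B$ is negligible, since $|v|\les h^{-4}t^{-\mu}$ there. We have $Yu=(1+O(h^4))v+O(t^{-\mu})$. Also $Y\V=O(h^{-1/2})$, because $D\nabla\rho=\nabla\lambda$. By \eqref{L1}, up to a negligible error,
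\begin{equation}\label{K1}
u(t_0,x_0)=-\frac1{4\pi}\int_{\Sp}\Big(\frac{s\,G(\omega)}{t_0-x_0\cdot\omega}+O(h^4)\Big)\int v^2\,d\rho\,d\omega .
\end{equation}

Along the curve, $t=(1+O(h^4))s$ and $e^\lambda d\sigma=t^{-1}\pa_qr\,|dq|$. By \eqref{scat}, \eqref{Av} and \eqref{L1}, again up to a negligible error,
\begin{equation}\label{K2}
\int v^2\,d\rho=\frac{1+O(h^3)}s\int_{q_b}^0A^2A_1s^{GA/2}\,dq .
\end{equation}
Here $q_b$ is the value of $q$ where the curve meets $\B$. A leaf with $-s\le q\le q_b$ starts at a time $t_q\gtrsim t_0$. Evaluating \eqref{Av} and \eqref{scat} at that time, we find $|A|\les t_q^{4\kappa-\mu}$ and $A_1s^{GA/2}\sim(s/t_q)^{GA/2}\les1$. So replacing $q_b$ by $-s$ in \eqref{K2} causes only a negligible error.

The derivation of \eqref{K2} applies equally to the slice $t=t_0$. With \eqref{decay}, it gives $\int_{\Sp}\mathcal S(t_0,\omega)\,d\omega\les t_0^{1-\gamma}$. Also $\mathcal S(s,\omega)\les\mathcal S(t_0,\omega)$, since $s\le t_0$ and $s\sim t_0$. Thus the integral in \eqref{tail} is $O(t_0^{-\gamma})$, and the factors $O(h^3)$ and $O(h^4)$ in \eqref{K1} and \eqref{K2} contribute $O(t_0^{-\gamma-3\kappa})$. This proves \eqref{tail}.

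Finally, suppose that $G$ does not change sign and that $0<a'<a_\infty$. Then $\frac12GA>a'$ on a nonempty open set, and the integrand in \eqref{tail} has a fixed sign. The absolute value of the integral is therefore at least a positive multiple of $t_0^{a'-1}$. Letting $a'\uparrow a_\infty$ gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm3}}

\begin{lem}\label{pulse}
Let $M_0=2\|\pa_yf\|_{L^\infty}+1$. For every $N_0$ there is an $M$ such that, for all small $\delta$, there are $(M_0,N_0,M,M\delta^{1/2})$-admissible data of the form stated in Theorem \ref{thm3}.
\end{lem}

\begin{proof}
Put $u=\delta U(t,y,\omega)$ with $y=(r-t)/\delta$. Then \eqref{qwe} becomes
\[2\pa_t\pa_yU=\Phi[U]:=\delta\pa_t^2U-\frac2r\pa_yU-\frac\delta{r^2}\Delta_\omega U-\delta\big(g(\delta U)-m\big)^{\alpha\beta}\pa_\alpha\pa_\beta U,\qquad r=t+\delta y .\]
The derivatives in the last term are the Cartesian ones, and elsewhere $\pa_t$ is taken at fixed $y$. We solve
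\[U=f+\frac12\int_1^t\int_0^y\Phi[U]\]
in formal power series in $\delta$ and $t-1$, with coefficients smooth in $(y,\omega)$. Give $\delta$ weight two and $t-1$ weight one. If two series agree up to some weight, then so do their images under $\Phi$, and the time integral raises the weight by one. So the iteration starting from $f$ converges formally. All coefficients vanish near $\{y\ge0\}$.

Suppose that $f=0$ for $y\le-R$. On $\{y\le-R\}$, let $\mathcal P$ be the class of formal series in $\delta$, $\delta y$ and $t-1$ with coefficients in $C^\infty(\Sp)$. Then $\Phi$ maps $\mathcal P$ into $\delta\mathcal P$, and integration in $y$ maps $\delta\mathcal P$ into $\mathcal P$. Hence $U\in\mathcal P$ there.

Truncate $U$ at a large weight. Let $u_{\rm app}$ be $\delta$ times the truncation, multiplied by a fixed cutoff that vanishes near $r=0$ and equals $1$ for $r\ge1/2$. We take the Cauchy data of $u_{\rm app}$ at $t=1$. They have the stated form, and $|\pa u|\le M_0$ for small $\delta$.

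For $y\le-R$ the truncation is a polynomial in $(\delta,r-t,t-1)$. There the data are $O(\delta)$ in every $C^k$ norm, and so $\pa Z^Iu=O(\delta)$ at $t=1$. For $-R\le y\le0$, the derivatives of order at most $N_0$ of the error that $u_{\rm app}$ leaves in \eqref{qwe} are, at $t=1$, bounded by as high a power of $\delta$ as we wish. Computing one more time derivative from \eqref{qwe} loses only a fixed power of $\delta$. So if the weight is large enough, the derivatives of $u$ and $u_{\rm app}$ of order at most $N_0+1$ differ by $O(\delta)$ at $t=1$. Finally $\pa Z^Iu_{\rm app}=O(1)$ in this shell, because $Sy=y$, $\Omega_{ij}y=0$ and $\Omega_{0i}y=-\omega_iy$. The shell has volume $O(\delta)$, and the lemma follows.
\end{proof}

For these data $a_0=a_f$ and $\eps=M\delta^{1/2}$. Since $M_0$ does not depend on $N_0$, part a) follows from Theorems \ref{thm1} and \ref{thm2}.

For part b), put $T_\delta=\delta^{-(1-\beta/2)/(a_f-1)}$, so that $\delta T_\delta^{a_f-1}=\delta^{\beta/2}$. If $\theta$ is small in terms of $\beta$ and $a_f$, then \eqref{range} holds with $T_*=2T_\delta$ for all small $\delta$. We take the corresponding $N_0$ in Lemma \ref{pulse} and apply Proposition \ref{main}.

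Let $1<a'<a''<a_f$. Choose $\omega$ and an interval $[y_1,y_2]$ on which $\frac12G(\omega)\pa_yf\ge a''$. The leaves with $q\in[\delta y_1,\delta y_2]$ are old, since $\delta\ll h_0^4$. By \eqref{ode}, on these leaves and at this $\omega$, we have $\frac12Gv\ge a'$ and $\pa_qr\ge\frac12t^{a'}$. In particular $v$ has a fixed sign there. Integrating along the ray, we get
\[2\|u(t)\|_{L^\infty}\ge\frac1t\int_{\delta y_1}^{\delta y_2}|v|\,\pa_qr\,dq\gtrsim\delta t^{a'-1}.\]
If $a'$ is close enough to $a_f$, then $\delta T_\delta^{a'-1}\ge\delta^{3\beta/4}$. Hence $\|u(T_\delta)\|_{L^\infty}\ge\delta^\beta$ for small $\delta$. \qed

\end{document}
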